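# Enumerating Homomorphisms to a Fixed Structure

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a fixed finite relational structure $\mathbb B$, we study the problem of listing all homomorphisms from an input structure to $\mathbb B$. This problem was classified for two-element structures in 1997. For larger structures it has remained open, even after the proof of the CSP dichotomy conjecture. We prove a dichotomy for every finite $\mathbb B$. Either the first $m$ solutions of an instance of size $n$ can be listed in time $(m+1)^{O(\log^2 n)}$, or it is NP-complete to decide whether an instance has a solution outside a given set of constant size. The dividing line is algebraic and decidable. Unless NP is contained in quasi-polynomial time, this determines exactly which finite-domain CSPs can be enumerated in incremental, or in total, quasi-polynomial time.

## 1. Introduction

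A constraint satisfaction problem (CSP) asks for a homomorphism from a structure $\mathbb A$, which describes the variables and constraints, to a structure $\mathbb B$, which describes the values. In many applications one wants all the solutions. Bulatov, Dalmau, Grohe and Marx [7] asked which restrictions make this enumeration problem tractable. They treated restrictions on $\mathbb A$, and showed that a classification of those would have to settle the Feder–Vardi dichotomy conjecture. For the other basic restriction, in which the *template* $\mathbb B$ is fixed, they could point only to initial results.

The Feder–Vardi conjecture has since been proved by Bulatov [6] and Zhuk [20]. Its counterpart for enumeration has stayed open; it is Open Problem 7.7 in Strozecki's survey [17]. Creignou and Hébrard [9] solved the Boolean case. There, polynomial delay is possible for Horn, dual Horn, affine and bijunctive templates, and for no others unless P = NP. Their backtracking algorithm works on any domain if the CSP remains tractable when values can be prescribed [8]. Schnoor and Schnoor [16] showed that larger domains admit further algorithms, and that polymorphisms do not determine the complexity of enumeration.

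The difficulty is that easy solutions can pay for hard ones, an effect already used in [7]. Let $\mathbb B$ be the disjoint union of a triangle and a loop. A connected graph has one obvious homomorphism to $\mathbb B$, and finding a second one is NP-hard. If the loop is replaced by an edge with loops at both ends, there are exponentially many obvious solutions. Listing them leaves enough time to find the 3-colourings by brute force. If only one end of the edge has a loop, the obvious solutions are the independent sets, and there may be few or many of them. A classification has to account for every way in which one part of a template can pay for another.

Our main result, Theorem 3.4, is such a classification for all finite templates. We call $\mathbb B$ *productive* if every nontrivial family of lists of values admits a nontrivial operation that passes through a tractable structure. For productive templates we enumerate in incremental quasi-polynomial time. For all other templates, finding another solution is NP-hard. Productivity is decidable. As an illustration, we obtain an explicit classification for undirected graphs.

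The algorithm (Section 4) solves a tractable relaxation of the instance. If the relaxation allows all combinations of values on logarithmically many variables, we turn these combinations into many true solutions. Otherwise we split the instance into few instances with shorter lists. The splitting adapts the potential argument by which Alon, Hanneke, Holzman and Moran [1] disambiguate partial concept classes. The relaxation and the hardness reduction (Section 5) use free structures and gadgets familiar from the algebraic theory of promise CSPs [2].

The main work is to prove that these two cases are exhaustive (Section 6). The solutions that pay for a hard part may themselves be hard to find, and we must exclude circular dependencies. We pass to a structure in which every nonconstant term is surjective, and distinguish an absorbing case from a subtractive one. This is in the spirit of tame congruence theory [14] and of Szendrei's work on surjective algebras [18], although we use no results from either.

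The theorem leaves two questions open. We do not know whether its quasi-polynomial bound can be made polynomial, and we do not classify polynomial delay. Section 7 shows that the first question contains the 3-compatible colouring problem, for which the step from quasi-polynomial to polynomial time was itself a well-known problem [10, 11].

## 2. Preliminaries

**Structures.** All structures are finite, over a finite vocabulary of relation symbols of positive arity. We fix a template $\mathbb B$ with universe $B$ of size $q$, and an odd prime $p>q$. Constants in $O(\cdot)$ depend on $\mathbb B$. The input structure is $\mathbb A$, and $n\ge2$ is its size. A *solution* is a homomorphism $\mathbb A\to\mathbb B$. We consider two problems.

> $\mathrm{ECSP}(-,\mathbb B)$
> *Instance:* A structure $\mathbb A$.
> *Problem:* List all solutions, each once.

> $\mathrm{Another}(\mathbb B)$
> *Instance:* A structure $\mathbb A$ and a set $S$ of solutions.
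> *Problem:* Decide whether there is a solution outside $S$.

An enumeration algorithm runs in *total* quasi-polynomial time if its running time is quasi-polynomial in $n$ plus the number of solutions. It runs in *incremental* quasi-polynomial time if, for every $m$, it has output $m$ solutions or finished within time quasi-polynomial in $n+m$.

**Sorted structures.** A *sorted structure* $\mathbb L$ has its universe partitioned into nonempty *sorts* $L_i$, $i\in I$. The *type* of a tuple in a relation is the sequence of the sorts of its entries. The product of sorted structures $\mathbb L,\mathbb M$ with the same index set has sorts $L_i\times M_i$, and its relations hold coordinatewise. Thus an element of $\mathbb L^k$ is a $k$-tuple from a single sort. Homomorphisms between sorted structures with the same index set are required to respect sorts.

A sorted structure $\mathbb T$ is *Taylor* if there is a homomorphism $w:\mathbb T^p\to\mathbb T$ that is *idempotent* and *cyclic*:
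$$w(x,\dots,x)=x,\qquad w(x_1,\dots,x_p)=w(x_2,\dots,x_p,x_1).$$

**Algebraic tools.** We use two published theorems.

**Theorem 2.1** (Bulatov [6], Zhuk [20]). *If a finite set of relations on a finite domain is preserved by an idempotent cyclic operation of arity at least two, then its CSP is solvable in polynomial time.*

Fix a Taylor structure $\mathbb T$. Given $\mathbb A$, a sort for each of its elements, and prescribed values for some elements, we can find a conforming homomorphism $\mathbb A\to\mathbb T$, if one exists, in polynomial time. To see this, split the relations of $\mathbb T$ by type, and add all sorts and singletons as unary relations. Extend $w$ by a fixed value on tuples that mix sorts. Then apply Theorem 2.1, fixing one value at a time.

**Theorem 2.2** (Taylor [19], Barto and Kozik [3]). *An idempotent algebra with fewer than $p$ elements either has a cyclic term operation of arity $p$, or generates a variety containing a two-element algebra all of whose operations are projections.*

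## 3. Tractable templates for enumeration

A finite family $(L_i)_{i\in I}$ of nonempty subsets of $B$ defines a *list structure* $\mathbb L$. Its sort $i$ is a copy of the list $L_i$. A tuple belongs to a relation of $\mathbb L$ if the underlying tuple belongs to that relation of $\mathbb B$. We call $\mathbb L$ *nontrivial* if some list has at least two elements.

An *operation* of $\mathbb L$ is a homomorphism $f:\mathbb L^k\to\mathbb B$, where $k\ge1$. It is *trivial* if it is constant on each sort. Its *diagonal* is the unary operation $f(x,\dots,x)$. A *term* is an operation whose values on sort $i$ lie in $L_i$, that is, a homomorphism $\mathbb L^k\to\mathbb L$.

**Definition 3.1.** A list structure $\mathbb L$ is *productive* if there are a Taylor structure $\mathbb T$ with the same index set and homomorphisms
$$\mathbb L^k\xrightarrow{\ f\ }\mathbb T\xrightarrow{\ h\ }\mathbb B$$
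such that $h\circ f$ is nontrivial. The template $\mathbb B$ is *productive* if all its nontrivial list structures are.

A nontrivial list structure that is Taylor is productive. In general, however, $h\circ f$ may leave the lists, and its diagonal may be trivial.

Let $\mathcal G$ be a nonempty set of operations of $\mathbb L$, of any arities, with a common diagonal. The *image* $\mathcal G(\mathbb L)$ is the list structure whose $i$-th list consists of all values taken on sort $i$ by members of $\mathcal G$.

**Lemma 3.2.** *Let $\mathcal G$ have common diagonal $g$.*

1. *The image $\mathcal G(\mathbb L)$ is nontrivial if and only if some member of $\mathcal G$ is.*
2. *Let $\mathcal H$ be a set of operations of $\mathcal G(\mathbb L)$ with common diagonal $r$. Let $\mathcal H\circ\mathcal G$ consist of the operations $\varphi(G_1(\mathbf x_1),\dots,G_s(\mathbf x_s))$, where $\varphi\in\mathcal H$, the $G_i$ lie in $\mathcal G$, and the tuples of variables are disjoint. Then $\mathcal H\circ\mathcal G$ has common diagonal $r\circ g$, and its image is $\mathcal H(\mathcal G(\mathbb L))$.*
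3. *If $\mathcal G(\mathbb L)$ is productive, so is $\mathbb L$.*

*Proof.* A trivial member of $\mathcal G$ takes the same value as $g$ on each sort, which gives (1). Each member of $\mathcal G$ is a homomorphism into $\mathcal G(\mathbb L)$, which gives (2). If $h\circ f$ shows that $\mathcal G(\mathbb L)$ is productive, then by (1) and (2) some member of $\{h\circ f\}\circ\mathcal G$ is nontrivial. This member passes through the same Taylor structure. ∎

For a unary operation $g$, let $\mathbb L_g$ be the image of $\mathbb L$ under the set of all operations with diagonal $g$.

**Definition 3.3.** A list structure $\mathbb L$ is an *obstruction* if it is not Taylor and, for every $g$ with $\mathbb L_g$ nontrivial, there is a homomorphism $r:\mathbb L_g\to\mathbb L$ such that $r\circ g$ is the identity.

**Theorem 3.4.** *Let $\mathbb B$ be a finite structure.*

1. *If $\mathbb B$ is productive, there is an algorithm that, given $\mathbb A$ and $m\ge1$, outputs either all solutions or more than $m$ distinct solutions, in time $(m+1)^{O(\log^2n)}$.*
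2. *If $\mathbb B$ is not productive, then it has an obstruction, and $\mathrm{Another}(\mathbb B)$ is NP-complete even for sets $S$ of bounded size.*

*It is decidable, given $\mathbb B$, which case holds.*

**Corollary 3.5.** *Assume that NP is not contained in quasi-polynomial time. Then the following are equivalent:*

1. *$\mathbb B$ is productive;*
2. *$\mathrm{ECSP}(-,\mathbb B)$ is solvable in incremental quasi-polynomial time;*
3. *$\mathrm{ECSP}(-,\mathbb B)$ is solvable in total quasi-polynomial time;*
4. *$\mathrm{Another}(\mathbb B)$ is solvable in quasi-polynomial time.*

*Proof.* For (1)⇒(2), run the algorithm with $m=1,2,4,\dots$ and suppress repetitions. The implication (2)⇒(3) is immediate. For (3)⇒(4), run the enumeration for the time allowed on an instance with $|S|$ solutions. There is no further solution exactly if it finishes and outputs $S$. Theorem 3.4(2) gives (4)⇒(1). ∎

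## 4. Enumeration by splitting lists

In this section we prove Theorem 3.4(1). We first construct a tractable relaxation whose solutions can be combined into true solutions.

**Lemma 4.1.** *If $\mathbb L$ is productive, then it is a substructure of a Taylor structure $\mathbb F$ that has a homomorphism $\hat f:\mathbb F^k\to\mathbb B$ whose restriction to $\mathbb L^k$ is nontrivial.*

*Proof.* Take $\mathbb T,f,h$ from Definition 3.1, and let $w$ be the idempotent cyclic operation of $\mathbb T$. The algebras $(T_i;w)$ generate a nontrivial locally finite variety. Let $F_i$ be its free algebra on the generating set $L_i$. For each relation symbol $R$ and each type, let the tuples of that type in $R^{\mathbb F}$ be the subalgebra generated by the tuples of that type in $R^{\mathbb L}$. The basic operation of the variety makes $\mathbb F$ Taylor.

Every homomorphism $\varphi:\mathbb L\times\mathbb Y\to\mathbb T$ extends to $\mathbb F\times\mathbb Y$. Indeed, for $y\in Y_i$, extend $\varphi(\cdot,y)$ to an algebra homomorphism $F_i\to T_i$. Fix $\mathbf y\in R^{\mathbb Y}$. The tuples $\mathbf z$ of the same type with $\varphi(\mathbf z,\mathbf y)\in R^{\mathbb T}$ form a subalgebra. It contains the generators, and hence all tuples of that type in $R^{\mathbb F}$.

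Apply this to each of the $k$ arguments of $f$ in turn, and compose with $h$. ∎

A *box* $\Lambda$ assigns to every element $x$ of $\mathbb A$ a nonempty list $\Lambda(x)\subseteq B$. A solution *lies in* $\Lambda$ if it maps each $x$ into $\Lambda(x)$.

**Lemma 4.2.** *Let $\mathbb B$ be productive, and let $\Lambda$ be a box in which not all lists are singletons. In time $(m+1)^{O(\log^2n)}$ we can find either*

1. *more than $m$ solutions, or*
2. *a list $L$ of $\Lambda$ and a family of boxes that together contain all solutions lying in $\Lambda$, each obtained from $\Lambda$ by replacing every occurrence of $L$ by a proper subset.*

*Proof.* Let $\mathbb L$ be the list structure formed by the distinct lists of $\Lambda$. There are finitely many possibilities for $\mathbb L$, so the data $\mathbb F,\hat f$ of Lemma 4.1 can be built into the algorithm. Choose a list $L$ and tuples $\mathbf a,\mathbf a'\in L^k$ with $\hat f(\mathbf a)\ne\hat f(\mathbf a')$. Let $Y$ be the set of elements of $\mathbb A$ whose list is $L$.

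A *relaxed solution* is a homomorphism $\mathbb A\to\mathbb F$ that sends each $x$ into the sort indexed by $\Lambda(x)$. Every solution lying in $\Lambda$ is a relaxed solution. If $g_1,\dots,g_k$ are relaxed solutions, then $\hat f(g_1,\dots,g_k)$ is a solution, which need not lie in $\Lambda$.

A partial map $\tau$ from $Y$ to $L$ is *supported* if it extends to a relaxed solution. We can test this, and find an extension, in polynomial time. Say that $\tau$ *shatters* $Z\subseteq Y\setminus\operatorname{dom}\tau$ if $\tau\cup\eta$ is supported for every $\eta:Z\to L$. Let $s(\tau)$ be the number of sets shattered by $\tau$. Then $s(\tau)\ge1$ exactly if $\tau$ is supported.

Put $d=\lfloor\log_2m\rfloor+1$, and search for a set $Z$ of size $d$ shattered by the empty map. Suppose we find one. For each $Z'\subseteq Z$, choose relaxed solutions $g_1,\dots,g_k$ such that $g_i$ equals $a_i$ on $Z'$ and $a'_i$ on $Z\setminus Z'$. The solution $\hat f(g_1,\dots,g_k)$ equals $\hat f(\mathbf a)$ on $Z'$ and $\hat f(\mathbf a')$ on $Z\setminus Z'$. This yields $2^d>m$ distinct solutions.

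Otherwise every set shattered by any $\tau$ has fewer than $d$ elements. Hence $s(\tau)\le(n+1)^d$, and $s(\tau)$ can be computed in time $n^{O(d)}$. For $y\in Y\setminus\operatorname{dom}\tau$ and $a\in L$, write $\tau_a=\tau\cup\{y\mapsto a\}$. A set $Z$ shattered by some $\tau_a$ is shattered by $\tau$. If $Z$ is shattered by all the $\tau_a$, then $\tau$ also shatters $Z\cup\{y\}$. Since $|L|\le2(|L|-1)$, it follows that
$$\sum_{a\in L}s(\tau_a)\le(|L|-1)\,s(\tau).$$
So some $a$ satisfies $s(\tau_a)\le(1-1/q)\,s(\tau)$.

Start with $\tau=\emptyset$ and process the elements $y\in Y$ in order. At each $y$, choose such an $a$ and branch:

- give $y$ the list $\{a\}$ and replace $\tau$ by $\tau_a$; or
- give $y$ the list $L\setminus\{a\}$ and keep $\tau$.

Discard a branch when $\tau$ is unsupported. Support always refers to the original box $\Lambda$. Every solution in $\Lambda$ follows a branch that is never discarded. On any surviving branch the first option is taken at most $qd\ln(n+1)$ times. The search tree therefore has $n^{O(d\log n)}=(m+1)^{O(\log^2n)}$ nodes, and its surviving leaves give the required boxes. ∎

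*Proof of Theorem 3.4(1).* Start with the box whose lists all equal $B$. Apply Lemma 4.2 recursively, stopping if it finds more than $m$ solutions. A box consisting of singletons is checked directly.

To bound the depth, number the subsets of $B$ in an order extending inclusion, and give the $i$-th subset weight $2^i$. The total weight of the distinct lists in a box decreases with each application. The depth of the recursion is thus bounded in terms of $q$, and the time bound follows. ∎

## 5. Hardness results

**Theorem 5.1.** *If $\mathbb B$ has an obstruction, then $\mathrm{Another}(\mathbb B)$ is NP-complete, even for sets $S$ of bounded size.*

*Proof.* Membership in NP is clear. Let $\mathbb L$ be an obstruction. It is nontrivial, because it is not Taylor.

Let $w,w'$ be idempotent $p$-ary terms, and let $\sigma$ shift a $p$-tuple cyclically. The term
$$w'\big(w(\mathbf x),w(\sigma\mathbf x),\dots,w(\sigma^{p-1}\mathbf x)\big)$$
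is cyclic on every sort on which $w$ or $w'$ is cyclic. As $\mathbb L$ is not Taylor, there must be a sort on which no idempotent $p$-ary term is cyclic. Apply Theorem 2.2 to the algebra that the idempotent terms induce on this sort. We obtain an interpretation of the idempotent terms as projections on a two-element set that respects all identities between them.

We reduce from positive 1-in-3-SAT. Given a formula, introduce an unknown binary operation $f_v$ for each variable $v$, and an unknown ternary operation $f_C$ for each clause $C=(v_1,v_2,v_3)$. Require that all these operations have the same diagonal, and that
$$f_{v_1}(x,y)=f_C(y,x,x),\quad f_{v_2}(x,y)=f_C(x,y,x),\quad f_{v_3}(x,y)=f_C(x,x,y).$$
Construct $\mathbb A$ from a copy of $\mathbb L^2$ for each variable and a copy of $\mathbb L^3$ for each clause, identifying elements as these equations prescribe. Homomorphisms $\mathbb A\to\mathbb B$ correspond exactly to families of operations satisfying the equations.

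Let $S$ consist of the families in which every operation is trivial. There is one such family for each trivial unary operation. So $S$ has bounded size and is easy to construct.

A satisfying assignment gives a family of projections. Here $f_v(x,y)=y$ exactly when $v$ is true, and $f_C$ selects the position of the true variable of $C$. This family lies outside $S$.

Conversely, take a family outside $S$, with common diagonal $g$. Then $\mathbb L_g$ is nontrivial, so Definition 3.3 supplies $r$. The maps $r\circ f_v$ and $r\circ f_C$ are idempotent terms satisfying the same equations. Interpret them as projections, and make $v$ true if $r\circ f_v$ becomes the second projection. Exactly one variable of each clause is then true. ∎

**Lemma 5.2.** *An obstruction is not productive.*

*Proof.* Suppose $h\circ f$ is a nontrivial operation of an obstruction $\mathbb L$ that passes through a Taylor structure with operation $w$. Let $g_0$ be the diagonal of $f$, and let $g=h\circ g_0$. Then $\mathbb L_g$ is nontrivial, so there is $r$ as in Definition 3.3. The operation $t=h(w(g_0(x_1),\dots,g_0(x_p)))$ is cyclic and has diagonal $g$. Hence $r\circ t$ is an idempotent cyclic term, a contradiction. ∎

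## 6. Towers of terms

It remains to prove that the two cases are exhaustive.

**Theorem 6.1.** *If $\mathbb B$ has no obstruction, then it is productive.*

Let $\nu(\mathbb L)$ be the largest size of a list in any image of $\mathbb L$. By Lemma 3.2, passing to an image does not increase $\nu$. Suppose that Theorem 6.1 fails, and take a nontrivial, nonproductive list structure with $\nu$ as small as possible. Its nontrivial images are also nonproductive. We choose one with good properties, construct from it a list structure with smaller $\nu$, and derive a contradiction.

**Minimal images.** Distinguish an arbitrary element, written $0$, in each list. In an image under operations with diagonal $g$, distinguish the elements $g(0)$. There are finitely many such pointed list structures on our index set, and "is an image of" is a preorder on them.

Among the nontrivial pointed images of our structure, consider those that are an image of each of their own nontrivial images. Let $\mathbb L$ be one of them with $\sum_i|L_i|$ minimum. For the rest of this section, *terms are required to map $(0,\dots,0)$ to $0$*. We have two properties.

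- **(M1)** Suppose that $\mathcal G$ has common diagonal $g$ and $\mathcal G(\mathbb L)$ is nontrivial. Then there is a set $\mathcal H$ of operations of $\mathcal G(\mathbb L)$, with common diagonal $r$, such that $\mathcal H(\mathcal G(\mathbb L))=\mathbb L$ and $r(g(0))=0$. The members of $\mathcal H\circ\mathcal G$ are terms, and one of them is nontrivial.
- **(M2)** Every nontrivial term is surjective on every sort.

Property (M1) restates the choice of $\mathbb L$, together with Lemma 3.2. For (M2), the image of a nontrivial term was also a candidate for $\mathbb L$, so its lists cannot be smaller. In particular, a nontrivial unary term is a permutation, and its inverse, being a power of it, is a term.

**Lemma 6.2.** *Some nontrivial term has a trivial diagonal.*

*Proof.* Suppose not. Whenever $\mathbb L_g$ is nontrivial, (M1) gives a homomorphism $r:\mathbb L_g\to\mathbb L$ such that $r\circ g$ is the diagonal of a nontrivial term. So $r\circ g$ is a permutation, and $(r\circ g)^{-1}\circ r$ is as required in Definition 3.3. Also $\mathbb L$ is not Taylor, since it is not productive. Thus $\mathbb L$ is an obstruction, a contradiction. ∎

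Consequently the constant $0$ is a term and can be substituted for variables. A term is trivial exactly if it is identically zero.

**Towers.** Let $t(\mathbf x_1,\dots,\mathbf x_p)$ be an operation whose variables form $p$ groups of equal length. Its *rotation* is $t(\mathbf x_2,\dots,\mathbf x_p,\mathbf x_1)$, and its *contraction* is $t(\mathbf x,\dots,\mathbf x)$.

A *tower* is a sequence $\mathcal D_0,\mathcal D_1,\dots$ of sets of terms, where the members of $\mathcal D_\ell$ have arity $kp^\ell$, such that

1. $\mathcal D_0$ consists of one nonzero term;
2. $\mathcal D_{\ell+1}$ is closed under rotation;
3. the contractions of the members of $\mathcal D_{\ell+1}$ are exactly the members of $\mathcal D_\ell$.

For a set $\mathcal D$ of operations of the same arity, write $\mathcal D(\mathbf x)=\{t(\mathbf x):t\in\mathcal D\}$. A set $\mathcal F$ of terms of the same arity *follows* $\mathcal D$ if its members agree wherever all members of $\mathcal D$ agree, and vanish wherever all members of $\mathcal D$ vanish. We call $\mathcal D$ *thin* if $\mathcal F(\mathbf w)\ne L_j$ whenever $\mathcal F$ follows $\mathcal D$, $|L_j|\ge2$, and $\mathbf w$ is a tuple from sort $j$.

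The next two lemmas construct a tower whose sufficiently high levels are thin. A nonzero term $u(x,y,\mathbf z)$ is *absorbing* if $u(0,y,\mathbf z)=u(x,0,\mathbf z)=0$ identically. The tuple $\mathbf z$ may be empty.

**Lemma 6.3.** *If there is no absorbing term, then there is a tower all of whose levels are thin.*

*Proof.* Choose a nonzero term $f$ with zero diagonal and of least arity. This arity is at least two. As $f$ is not absorbing, we can reorder its variables so that substituting $0$ for the last one leaves a nonzero term. By minimality, the diagonal $\alpha(x)=f(x,\dots,x,0)$ of this term is nonzero, so it is a permutation. Define $x-y=\alpha^{-1}(f(x,\dots,x,y))$. Then
$$x-x=0,\qquad x-0=x.$$
The term $\beta(y)=0-y$ is nonzero, since otherwise $x-(x-y)$ would be absorbing. So $\beta$ is a permutation, and $x+y=x-\beta^{-1}(y)$ satisfies $x+0=0+x=x$.

Let $\gamma(x)$ be the sum of $p$ copies of $x$, bracketed from the left. Suppose $\gamma$ were zero, and take $a\ne0$. Then $0$ is a periodic point of $y\mapsto y+a$, with period dividing $p$. The period is at most $q<p$, so it is one, contradicting $0+a=a$. Hence $\gamma$ is a permutation, and
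$$s(x_1,\dots,x_p)=\gamma^{-1}\big((\cdots(x_1+x_2)+\cdots)+x_p\big)$$
is idempotent. If all arguments but one are zero, the value of $s$ does not depend on the position of the remaining argument.

Let $\mathcal D_0$ consist of the identity. Let $\mathcal D_{\ell+1}$ consist of the terms $s(t(\mathbf x_1),\dots,t(\mathbf x_p))$ with $t\in\mathcal D_\ell$, and their iterated rotations. This is a tower. Call a tuple *axial* if it has at most one nonzero entry. By induction, the members of each $\mathcal D_\ell$ agree on axial tuples.

A term that vanishes on all axial tuples is zero. Otherwise, over all sorts, take a tuple with as few nonzero entries as possible at which the term is nonzero. Substituting $0$ for the variables at its zero entries gives an absorbing term.

Now let $\mathcal F$ follow $\mathcal D_\ell$, and let $F,F'\in\mathcal F$. The term $F-F'$ vanishes on axial tuples, so it is zero. Since $a-0=a$, the set $\mathcal F(\mathbf w)$ cannot contain both $0$ and a nonzero element. ∎

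**Lemma 6.4.** *If there is an absorbing term, then there is a tower whose sufficiently high levels are thin.*

*Proof.* A *multiple* of a term $s(\mathbf x)$ is a term $\kappa(s(\mathbf x),\mathbf x)$, where $\kappa$ is a term with $\kappa(0,\mathbf x)=0$. Being a multiple is a preorder, and a multiple of $s$ vanishes wherever $s$ does. A nonzero term $e(\mathbf x)$ is *stable* if
$$u(e(\mathbf x),e(\mathbf x),\mathbf x)=e(\mathbf x)$$
for some absorbing $u$. Identifying variables in a stable term gives a term that is stable or zero.

**Claim 1.** *Every sort $L_j$ with $|L_j|\ge2$ contains an element $b\ne0$ such that any term taking the value $b$ has a stable multiple, after dummy variables are added.*

For $a\in L_j$, let $J(a)$ be the set of values $\kappa(a,\mathbf c)$, where $\mathbf c$ is a tuple from $L_j$ and $\kappa$ is a term with $\kappa(0,\mathbf z)=0$. Note that $a\in J(a)$, and that $a'\in J(a)$ implies $J(a')\subseteq J(a)$. Among the nonzero elements, choose $b$ with $J(b)$ maximal under inclusion.

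By (M2), $b$ is a value of an absorbing term, at arguments $a,a',\dots$ with $a,a'\ne0$. Then $b\in J(a)\cap J(a')$, so maximality gives $a,a'\in J(b)$. Substituting the corresponding terms $\kappa$ into the first two arguments, we obtain an absorbing term $u$ and a tuple $\mathbf c$ with $u(b,b,\mathbf c)=b$.

Suppose $F(\mathbf w)=b$. Regard $F$ as a term in variables $(\mathbf x,\mathbf z)$, and let $\mathcal S$ be the finite set of its multiples that take the value $b$ at $(\mathbf w,\mathbf c)$. Choose $e\in\mathcal S$ that is a multiple of each of its own multiples in $\mathcal S$. One of these multiples is $u(e,e,\mathbf z)$. Thus $e=\kappa(u(e,e,\mathbf z),\mathbf x,\mathbf z)$ for some $\kappa$ that vanishes when its first argument is zero. So $e$ is stable, which proves the claim.

In particular, stable terms exist. The *rank* of a nonzero term is the least number of distinct entries in a tuple at which it is nonzero. It is at most $q$. Let $k$ be the largest rank of a stable term, and let $\mathcal E$ be the set of stable terms of arity $k$ and rank $k$. Identifying variables shows that $\mathcal E$ is nonempty. A member of $\mathcal E$ is nonzero only at tuples with pairwise distinct entries.

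Let $e\in\mathcal E$. A *test* for $e$ is a term $t(\mathbf x_1,\dots,\mathbf x_N)$, in any number $N$ of *blocks* of $k$ variables, with $t(\mathbf x,\dots,\mathbf x)=e(\mathbf x)$. A nonempty set $W\subseteq L_j^k$ is *valid* for $e$ if no test for $e$ vanishes when all its blocks are taken from $W$. Fix $e\in\mathcal E$ whose family of valid sets is minimal under inclusion.

**Claim 2.** *For each $N$, some test with $N$ blocks is nonzero exactly at the tuples whose blocks form a valid set.*

Let $u$ witness that $e$ is stable. If $t,t'$ are tests with $N$ blocks, so is $u(t,t',\mathbf x_1)$, and it vanishes wherever $t$ or $t'$ does. Combine in this way all the finitely many tests with $N$ blocks. If the blocks of a tuple form an invalid set, some test vanishes on a sequence of these blocks. Renaming its blocks gives a test with $N$ blocks that vanishes at the tuple. This proves the claim.

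Call the tests of Claim 2 *sharp*. Sharpness is preserved by permuting blocks and by contraction. Let $\mathcal D_\ell$ consist of the sharp tests with $p^\ell$ blocks that, for every $\ell'>\ell$, arise by repeated contraction from a sharp test with $p^{\ell'}$ blocks.

As $\ell'$ grows, the sets of tests arising in this way are finite, nonempty and decreasing, so they stabilize. Hence $\mathcal D_0=\{e\}$, and contraction maps $\mathcal D_{\ell+1}$ onto $\mathcal D_\ell$. A rotation at level $\ell+1$ is induced by a permutation of the blocks at any higher level. So the sets $\mathcal D_\ell$ form a tower.

**Claim 3.** *If $N=p^\ell\ge q^k$, then $\mathcal D_\ell$ is thin.*

Let $\mathcal F$ follow $\mathcal D_\ell$. Its members vanish at tuples whose blocks form an invalid set. They also agree at the tuples $(\mathbf x,\dots,\mathbf x)$; write $G(\mathbf x)$ for their common value there. Suppose that $\mathcal F(\mathbf w)=L_j$ with $|L_j|\ge2$. Take $b$ from Claim 1, and $F,F'\in\mathcal F$ with
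$$F(\mathbf w)=b,\qquad F'(\mathbf w)=0.$$

Let $e'(\mathbf x_1,\dots,\mathbf x_N,\mathbf z)$ be a stable multiple of $F$. By the choice of $k$, it is nonzero at some tuple $(\mathbf v_1,\dots,\mathbf v_N,\mathbf c)$ with at most $k$ distinct entries. As $F$ is nonzero there, the set $\{\mathbf v_1,\dots,\mathbf v_N\}$ is valid for $e$. In particular $e(\mathbf v_1)\ne0$. So $\mathbf v_1$ has $k$ distinct entries, and these include every entry of the whole tuple.

Consider the term that applies $e$ to $\mathbf x_1$ with one entry replaced by the corresponding entry of $\mathbf x_i$. This term is a test. So making the same replacement in $\mathbf v_1$ leaves its entries distinct, and the new entry must equal the old one. Therefore $\mathbf v_i=\mathbf v_1$ for all $i$.

Identify the variables of $e'$ according to the equalities in this tuple. The result is a stable $k$-ary term of the form
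$$e''(\mathbf x)=\lambda(G(\mathbf x),\mathbf x),\qquad\text{where }\lambda(0,\mathbf x)=0.$$
If $e''(\mathbf x)\ne0$, then $G(\mathbf x)\ne0$, so $\{\mathbf x\}$ is valid for $e$ and $e(\mathbf x)\ne0$. Thus $e''\in\mathcal E$. Moreover, both
$$t=\lambda(F(\mathbf x_1,\dots,\mathbf x_N),\mathbf x_1)\quad\text{and}\quad t'=\lambda(F'(\mathbf x_1,\dots,\mathbf x_N),\mathbf x_1)$$
are tests for $e''$.

Let $W$ be valid for $e''$. Since $|W|\le N$, we can list $W$ in $N$ blocks. The test $t$ is nonzero at this tuple, hence so is $F$, and $W$ is valid for $e$. By the minimality of $e$, the terms $e$ and $e''$ have the same valid sets.

The blocks of $\mathbf w$ form a valid set for $e$, because $F(\mathbf w)\ne0$. They do not form a valid set for $e''$, because $t'(\mathbf w)=0$. This contradiction proves the claim and the lemma. ∎

**The induction step.** Fix a tower from Lemma 6.3 or Lemma 6.4. Define a list structure $\mathbb K$ as follows. Its sorts are indexed by the pairs $(j,U)$ such that $U=\mathcal D_\ell(\mathbf w)$ for some $\ell$ and some tuple $\mathbf w$ from $L_j$. The list of sort $(j,U)$ is $U$. Since
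$$\mathcal D_\ell(\mathbf w)=\mathcal D_{\ell+1}(\mathbf w,\dots,\mathbf w),$$
each of these finitely many pairs occurs at every sufficiently high level.

Let $f$ be an $s$-ary operation of $\mathbb K$, and let $\mathbf t=(t_1,\dots,t_s)\in\mathcal D_\ell^s$. For $\mathbf x$ from $L_j$, put
$$f[\mathbf t](\mathbf x)=f(t_1(\mathbf x),\dots,t_s(\mathbf x)),$$
where $f$ is evaluated in sort $(j,\mathcal D_\ell(\mathbf x))$. The $t_i$ preserve the relations of $\mathbb B$, and $\mathbb K$ inherits its relations from $\mathbb B$. So $f[\mathbf t]$ is an operation of $\mathbb L$. We record the following fact.

> **(∗)** If $\mathcal D_\ell(\mathbf x)=\{a\}$, then $f[\mathbf t](\mathbf x)$ is the value of the diagonal of $f$ on sort $(j,\{a\})$.

All terms of the tower have the same diagonal. By (∗), if $f$ ranges over operations with a common diagonal, then the operations $f[\mathbf t]$, over all levels, also have a common diagonal.

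**Lemma 6.5.** $\nu(\mathbb K)<\nu(\mathbb L)$.

*Proof.* Suppose that the list $U'$ of sort $(j,U)$ in some image $\mathcal G(\mathbb K)$ has size at least $\nu(\mathbb L)\ge2$. Choose $\ell$ and $\mathbf w$ such that $\mathcal D_\ell$ is thin and $U=\mathcal D_\ell(\mathbf w)$. Let $\mathcal G^*$ consist of all $f[\mathbf t]$ with $f\in\mathcal G$ and $\mathbf t$ from $\mathcal D_\ell$, and put $\mathbb M=\mathcal G^*(\mathbb L)$.

We have $U'=\mathcal G^*(\mathbf w)\subseteq M_j$, so $U'=M_j$ by the definition of $\nu(\mathbb L)$. Also $|L_j|\ge2$, since operations with a common diagonal take only one value on a singleton sort.

Take $\mathcal H$ from (M1), applied to $\mathcal G^*$. Let $\mathcal F$ consist of the terms $\varphi(G_1(\mathbf x),\dots,G_s(\mathbf x))$ with $\varphi\in\mathcal H$ and $G_i\in\mathcal G^*$, now all in the same variables. Since $\mathcal G^*(\mathbf w)=M_j$ and $\mathcal H(\mathbb M)=\mathbb L$, we have $\mathcal F(\mathbf w)=L_j$.

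If $\mathcal D_\ell(\mathbf x)=\{a\}$, then by (∗) all members of $\mathcal F$ take the same value at $\mathbf x$. This value depends only on $a$ and its sort. For $a=0$ it is therefore their value at $(0,\dots,0)$, which is $0$. So $\mathcal F$ follows $\mathcal D_\ell$, contradicting thinness. ∎

By the minimality of $\nu(\mathbb L)$, the structure $\mathbb K$ is trivial or productive.

**Lemma 6.6.** *Some term equals its rotation and has a nonzero contraction.*

*Proof.* If $\mathbb K$ is trivial, then $\mathcal D_1$ has only one member, and this member has both properties.

Otherwise, let $f_0:\mathbb K^{s}\to\mathbb T$ and $h:\mathbb T\to\mathbb B$ show that $\mathbb K$ is productive. Let $w$ be the idempotent cyclic operation of $\mathbb T$. Let $\mathcal G^*$ consist of all operations $(h\circ f)[\mathbf t]$, where $f$ is a homomorphism from a power of $\mathbb K$ to $\mathbb T$ with the same diagonal as $f_0$, and $\mathbf t$ comes from a single, arbitrary level. These operations have a common diagonal. Their image is nontrivial, since $h\circ f_0$ takes two values on some sort $(j,U)$.

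We show that every $G=(h\circ f)[\mathbf t]\in\mathcal G^*$ is the contraction of a rotation-invariant member of $\mathcal G^*$. Let $\mathbf t$ come from level $\ell$, and choose $\mathbf t'$ from level $\ell+1$ with contraction $\mathbf t$. Write $\sigma$ for the cyclic shift of the $p$ groups of variables, and define
$$G'(\mathbf x)=h\Big(w\big(f(\mathbf t'(\mathbf x)),\,f(\mathbf t'(\sigma\mathbf x)),\dots,f(\mathbf t'(\sigma^{p-1}\mathbf x))\big)\Big).$$
Here everything is evaluated in the sort of $\mathbb K$ given by $\mathcal D_{\ell+1}(\mathbf x)$.

Since $\mathcal D_{\ell+1}$ is closed under rotation and $w$ is idempotent, $G'\in\mathcal G^*$. Since $\mathcal D_{\ell+1}(\sigma\mathbf x)=\mathcal D_{\ell+1}(\mathbf x)$ and $w$ is cyclic, $G'$ equals its rotation. Since $\mathcal D_{\ell+1}(\mathbf y,\dots,\mathbf y)=\mathcal D_\ell(\mathbf y)$, its contraction is $G$.

By (M1), there is a nonzero term $\varphi(G_1(\mathbf x_1),\dots,G_{s'}(\mathbf x_{s'}))$, where the $G_i$ lie in $\mathcal G^*$ and $\varphi$ is an operation of $\mathcal G^*(\mathbb L)$. Replace each $G_i$ by $G_i'$. Arrange the variables into $p$ groups, collecting corresponding groups of the $G'_i$. The resulting term is as required. ∎

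*Proof of Theorem 6.1.* Let $t'$ be the term from Lemma 6.6, and let $t$ be its contraction. Choose a sort $L_j$ with at least two elements, and list it as $\mathbf d=(d_1,\dots,d_k)$ with $d_1\ne0$.

By (M2), for every $i\le k$ there is a map $\pi_i$ from the argument positions of $t$ to $\{1,\dots,k\}$ with $t(\mathbf d\circ\pi_i)=d_i$. Define a homomorphism $\Phi:(\mathbb L^k)^p\to\mathbb L^k$ by
$$\Phi(\mathbf x_1,\dots,\mathbf x_p)_i=t'(\mathbf x_1\circ\pi_i,\dots,\mathbf x_p\circ\pi_i).$$
It is cyclic, and its diagonal $\delta$ fixes both $\mathbf d$ and $(0,\dots,0)$.

Choose $s\ge1$ with $\delta^{2s}=\delta^s$, and let $\mathbb T$ be the substructure of $\mathbb L^k$ induced on the range of $\delta^s$. The restriction of $\delta^{2s-1}\circ\Phi$ to $\mathbb T^p$ maps into $\mathbb T$ and is idempotent and cyclic. So $\mathbb T$ is Taylor.

Finally, compose $\delta^s:\mathbb L^k\to\mathbb T$ with the projection to the first coordinate. This operation takes both values $d_1$ and $0$ on sort $j$. Hence $\mathbb L$ is productive, contrary to its choice. ∎

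*Proof of Theorem 3.4.* Part (1) was proved in Section 4. Part (2) follows from Theorems 6.1 and 5.1.

By Theorem 6.1 and Lemma 5.2, $\mathbb B$ is productive exactly if it has no obstruction. Both alternatives have finite, checkable certificates.

For productivity, it suffices to exhibit $\mathbb T,f,h$ for each nontrivial list structure with pairwise distinct lists. There are finitely many of these, and repeated lists are handled by duplicating sorts of $\mathbb T$.

To check an obstruction, we need to compute the structures $\mathbb L_g$. Identifying variables shows that operations of arity at most $q$ already give all their elements. Searching for both kinds of certificate in parallel therefore decides which case holds. ∎

## 7. Graphs and edge-coloured graphs

For undirected graphs the criterion takes a simple form.

**Corollary 7.1.** *Let $\mathbb H$ be an undirected graph, possibly with loops. Suppose that $\mathbb H$ has an odd cycle of length at least three, and that no looped vertex has a neighbour other than itself. Then $\mathrm{Another}(\mathbb H)$ is NP-hard under Turing reductions. In all other cases $\mathbb H$ is productive.*

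*Proof.* In the first case, the solutions of a connected instance are the constant maps to loops and the homomorphisms to the loopless part of $\mathbb H$. Deciding whether the latter exist is NP-hard by the Hell–Nešetřil theorem [13].

In the other cases, let $\mathbb L$ be a nontrivial list structure. Below, $\mathbb T$ is always a list structure whose lists are all equal.

If two distinct looped vertices $a,b$ are adjacent, let $\mathbb T$ have lists $\{a,b\}$. It is Taylor, by the minimum operation, and every sort-respecting map $\mathbb L\to\mathbb T$ is a homomorphism. So $\mathbb L$ is productive. Assume now that there are no such vertices.

If all non-singleton lists consist of looped vertices, then the minimum in any fixed order makes $\mathbb L$ itself Taylor. So we may fix an unlooped element $v$ of a non-singleton sort.

If a looped vertex $a$ has an unlooped neighbour $b$, send $v$ to $b$ and every other element of $\mathbb L$ to $a$. The lists $\{a,b\}$ give a Taylor structure, by the minimum with $a<b$.

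It remains to consider graphs whose looped vertices have no other neighbours and whose loopless part is bipartite. Suppose this part contains a path $a,b,c$. Send $v$ to $c$, the other elements on its side to $a$, and those on the opposite side to $b$. Send looped elements, if there are any, to a fixed looped vertex $o$. The target is Taylor, by the following operation: return $o$ if some argument is $o$; otherwise return $b$ if most arguments are $b$, return $c$ if all are $c$, and return $a$ in the remaining cases.

If there is no such path, every component of $\mathbb H$ has at most two vertices. Order the components. Given $p$ arguments, take the first component that contains an odd number of them, and return the most frequent argument in it. This operation makes $\mathbb L$ Taylor. ∎

Our last example indicates what a polynomial version of Theorem 3.4 would have to contain.

**Example 7.2.** Let $B=\{1,2,3,0,*\}$. For each colour $c\in\{1,2,3\}$, let $\mathbb B$ have the relation
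$$E_c=\big(\{1,2,3\}^2\setminus\{(c,c)\}\big)\cup\big(\{0,*\}^2\setminus\{(*,*)\}\big).$$

This template is productive. Suppose first that a non-singleton list contains $*$ or all three colours. Send the triple $(*,*,*)$ or $(1,2,3)$ of that sort to $*$, and every other element of $\mathbb L^3$ to $0$. This is a nontrivial operation, because the chosen triple has no loop in any $E_c$. It passes through the Taylor structure with lists $\{0,*\}$.

Otherwise $\mathbb L$ is itself Taylor. Take the majority on tuples of colours, return $*$ on the list $\{*\}$, and return $0$ on all other tuples.

Now let $\mathbb A$ be a complete graph on $v$ vertices with edges coloured $1,2,3$. It has $v+1$ homomorphisms into $\{0,*\}$. Its other solutions are the vertex colourings in which no edge has the colour of both its endpoints. Thus $\mathrm{Another}(\mathbb B)$ contains the *3-compatible colouring problem*.

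Feder and Hell [11] solved that problem in quasi-polynomial time, and Cygan, Pilipczuk, Pilipczuk and Wojtaszczyk [10] later found a polynomial algorithm. By results of Bousquet, Lagoutte and Thomassé [4] and of Göös [12], the colourings cannot in general be covered by polynomially many boxes with lists of size two. This suggests that improving Theorem 3.4(1) to polynomial time needs more than the splitting of lists. Such an improvement would concern only the algorithm: by Theorem 3.4(2), no template outside the productive class can be enumerated in total polynomial time unless P = NP. It would make the productive templates exactly those enumerable in incremental polynomial time, in the sense of [5, 15], again unless P = NP.
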